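# Large graph limit for an SIS process started from a single infective in a random network

Claude

*Autonomous unpublished manuscript*

**Abstract.** An SIS epidemic (contact process) is started from one individual of a configuration model network whose degrees have a moment of order larger than two. For all rates at which an outbreak is possible, we prove that the prevalence and the frequencies of all local patterns follow deterministic curves, delayed by a single random variable, from the first case up to the endemic level. The curves are Laplace transforms of the limit in a Kesten–Stigum theorem, which we establish for the contact process on Galton–Watson trees. This is the counterpart, for a disease with reinfection, of the limit theorems behind Volz's equations.

## 1. Introduction and notation

This paper follows a disease that confers no immunity as it invades a random graph with prescribed degrees. An infectious individual contaminates each susceptible neighbor at rate $r>0$ and becomes susceptible again at rate $\beta>0$. This is the SIS model, or contact process.

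For the SIR model, where recovery is permanent, the large graph limit is well understood. Volz [21] derived a closed system of differential equations. Decreusefond, Dhersin, Moyal and Tran [6] proved that it governs the epidemic when a positive fraction of the population is initially infectious. They left aside the beginning of the outbreak, which was treated in [2, 3, 5, 12]: from a single infective, the epidemic follows a deterministic curve after a random delay. These works use the fact that an edge transmits at most once, so that the early epidemic is a branching process.

With reinfection there is no branching property, even on a tree, and the pairwise and effective degree equations used in applications are approximations [13]. Rigorous work has mainly concerned thresholds and extinction times [4, 10, 19, 20]. Limits on bounded time intervals follow from local convergence [7], but they are trivial when the initial proportion of infectives vanishes. On Galton–Watson trees, exponential growth in the supercritical phase was shown by Huang [9] and by Nam, Nguyen and Sly [20].

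The closest result to ours is due to Lalley and Su [14]. On random *regular* graphs, they locate the outbreak at time $(1+o(1))\alpha^{-1}\log n$, where $\alpha$ is the growth rate on the tree. To our knowledge, neither the duration of the rise, nor its shape, nor the law of its delay was known, even for regular graphs. We determine all three, for general degrees and in the whole supercritical phase.

The network $G_n$ is a configuration model (CM) on $n$ vertices with limiting degree distribution $(p_k)$. Set
$$q_k=\frac{(k+1)p_{k+1}}{\sum_\ell \ell p_\ell},\qquad \nu=\sum_k kq_k ,$$
and write $\mathrm{GW}(q)$ for the Galton–Watson tree with offspring law $q$. The local limit of $G_n$ is the tree $T$ whose root has degree of law $p$ and whose other vertices have offspring law $q$. On a tree, $\xi_t$ denotes the set of infectious vertices. We write $\mathbb P$ for the law of the epidemic started from the root of $T$, averaged over $T$, and $\theta$ for its probability of surviving forever. On $G_n$ the infectious set is $\xi^n_t$ and its size is $I^n_t$.

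A *shape* $F$ is a finite nonempty forest in which each vertex $v$ carries $d_v$ half-edges. Some are paired to form the edges of $F$, and the others are *free*. We set $\|F\|=\sum_{v\in F}(1+d_v)$. A *state* is a pair $x=(F,A)$, where $A$ is a set of vertices of $F$, and $\|x\|=\|F\|$. The *completion* of $F$ is obtained by attaching an independent $\mathrm{GW}(q)$ tree to each free half-edge. The law of the epidemic started from $A$ on the completion is $\mathbb P_x$.

We now outline the paper and its results. Section 2 constructs the model. In Section 3 we define a Malthusian parameter $\alpha$, which is positive if and only if $\theta>0$. In that case we prove (Theorem 1) that
$$e^{-\alpha t}|\xi_t|\longrightarrow W\quad\text{in }L^1,\qquad W>0\ \text{ a.s. on survival}.\tag{1.1}$$
For $z\ge0$, define
$$\Phi(z)=1-\mathbb E\,e^{-zW/\mathbb EW},\qquad \psi_x(z)=\mathbb E_x\,e^{-zW/\mathbb EW}.\tag{1.2}$$

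Section 4 contains the main result (Theorem 2). Start from one uniformly chosen infective. There are numbers $\alpha_n\to\alpha$ and random variables $W_n$, converging in law to $W$, such that for every $t_*>0$,
$$\sup_{0\le t\le \alpha_n^{-1}\log n+t_*}\Big|\frac{I^n_t}{n}-\Phi\Big(\frac{W_ne^{\alpha_nt}}{n}\Big)\Big|\longrightarrow0\quad\text{in probability}.\tag{1.3}$$
The function $\Phi$ increases from $0$ to $\theta$. In the same sense, for a connected state $x=(F,A)$, the proportion of copies of $F$ in which $A$ is entirely susceptible is close to $\psi_x(W_ne^{\alpha_nt}/n)$. Single vertices give the degree distribution of the susceptibles, and single edges give the numbers of edges of each type.

The place of Volz's equations is taken by a countable system for $u_x(t)=\psi_x(e^{\alpha t})$:
$$u_x'=\beta\sum_{v\in A}(u_{x^{-v}}-u_x)+r\sum_{v\in F\setminus A}d_v(A)\,(u_{x^{+v}}-u_x)+r\sum_{e}\sum_kq_k\,(u_{x^{e,k}}-u_x).\tag{1.4}$$
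Here $x^{\pm v}$ is $x$ with $v$ added to or removed from $A$, and $d_v(A)$ is the number of neighbors of $v$ in $A$. The index $e$ runs over the free half-edges of $A$, and $x^{e,k}$ is obtained by attaching at $e$ a new vertex of degree $k+1$ and adding it to $A$. Proposition 4.2 identifies the relevant solution. No finite closure is claimed.

The form of (1.2) is the one found by Barbour and Reinert [2] for SIR epidemics, and it has the same heuristic reading. An individual is infectious when the cluster growing backward in time from her meets the cluster growing forward from the first case. These clusters have independent amplitudes $\hat W$ and $W$, and they meet in a Poisson number of places, with mean proportional to $W\hat We^{\alpha t}/n$.

In the proof, the branching property is replaced by the following fact: the infections that enter a fresh subtree with a delay larger than $L$ have a relative effect $O(e^{-\alpha L})$. This gives (1.1). It also controls the cycles of the graph until a small positive fraction is infected, and it lets us cut the early epidemic into many pieces with independent locations.

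Degrees of infinite variance, and the long metastable period that follows the rise, are not studied here.

## 2. SIS model on a configuration model graph

### 2.1. Configuration model graph

Vertex $i\le n$ carries $d_i$ half-edges. The degrees may depend on $n$ and have an even sum. The multigraph $G_n$ is given by a uniform matching of the half-edges. Let $p^{(n)}$ be the empirical degree distribution, and define $q^{(n)}$ from $p^{(n)}$ as $q$ is defined from $p$. The following is in force throughout.

**Assumption 2.1.** The laws $p^{(n)}$ converge weakly to $p$, with $p_0<1$ and $\nu>1$. For some $\delta\in(0,1]$, $\sup_n\sum_kk^{2+\delta}p^{(n)}_k<\infty$.

A *copy* of a shape $F$ in a graph is an injective map $\iota$ of its vertices and half-edges that preserves degrees, incidence and the edges of $F$. If $F$ is connected, a given vertex lies in at most $|F|\prod_vd_v!$ copies.

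A shape, or a state, is *admissible* if $p_{d_v}>0$ for all its vertices. The graph $G_n$ converges locally in probability to $T$ [8, Chapter 4]. Hence, for connected admissible $F$,
$$n^{-1}\#\{\text{copies of }F\text{ in }G_n\}\longrightarrow\gamma_F>0\quad\text{in probability},\tag{2.1}$$
where $\gamma_F$ is the mean number of copies in $T$ that send a chosen vertex of $F$ to the root. For a state $y$ of shape $F$ we also write $\gamma_y$.

To *plant* $F$ in $G_n$ means to place its vertices and half-edges uniformly at random, respecting degrees, to pair half-edges as in $F$, and to complete the matching uniformly.

A *count* is a function $N(G,\xi)$ of a graph and a finite set of vertices, of one of two kinds. Either $N(G,\xi)=|\xi|$, or $N=N_y$ for a connected state $y=(F,A)$, where
$$N_y(G,\xi)=\#\{\text{copies }\iota\text{ of }F\text{ in }G:\ \iota(A)\cap\xi\ne\emptyset\}.$$
A count vanishes when $\xi=\emptyset$ and is additive over components. It changes by a bounded amount when one vertex is added to $\xi$, or when one edge is opened into two free half-edges.

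### 2.2. SIS epidemic on a CM graph

We use the graphical construction [15]. Each vertex carries a Poisson process of recoveries of rate $\beta$. Each half-edge carries a Poisson process of arrows of rate $r$, pointing to the other end of its edge. Recoveries and arrows are called *marks*. An *infection path* moves forward in time, may follow arrows, and avoids recoveries. A vertex is infectious at time $t$ if such a path leads to it from the initial set.

Reversing time and arrows preserves the law of the marks. Thus the set of vertices at time $s$ from which a path leads to $A\times\{t\}$ is distributed as the epidemic started from $A$, at time $t-s$. We refer to this as *duality*.

For a connected admissible state $x=(F,A)$, let $U^n_x(t)$ be the proportion of copies $\iota$ of $F$ in $G_n$ such that $\iota(A)\cap\xi^n_t=\emptyset$.

### 2.3. Exploration of the limiting tree

In the completion of $F$, each vertex $v\notin F$ has a parent and a tree of descendants $T_v$. In $T_v$ we regard the half-edge leading to the parent as free. For a set $H\supset F$ closed under taking parents, the *frontier* $\partial H$ is the set of children of $H$ outside $H$, and $\bar H=H\cup\partial H$.

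Let $H_t$ consist of $F$ and of the vertices infected by time $t$. Recording degrees, $x_t=(H_t,\xi_t)$ is a Markov chain on the countable set of states, whose generator is the right-hand side of (1.4). It does not explode, because the epidemic without recoveries is a branching process with finite mean. Let $(\mathcal F_t)$ be its filtration.

Given $\mathcal F_t$, the trees $T_v$, $v\in\partial H_t$, are independent $\mathrm{GW}(q)$ trees, and the marks after $t$ are fresh. Also, the event $\{v\in H_t\}$ is independent of $T_v$ and of the marks inside $T_v$. This gives Wald's identity: for a nonnegative function $f$ of a marked tree,
$$\mathbb E\sum_{v\in H_t\setminus F}f(T_v)=\mathbb E|H_t\setminus F|\;\mathbb Ef(\mathrm{GW}(q)).\tag{2.2}$$

Let $\Gamma_v(s,t)$ be the set of vertices reached by time $t$ by the paths that enter $v$ from its parent after time $s$ and then stay in $T_v$. The parent is thus treated as permanently infectious, as in the root-added process of [4]. The set is empty if $t\le s$. Given $\mathcal F_s$, the variables $|\Gamma_v(s,t)|$, $v\in\partial H_s$, are i.i.d.

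The letters $C,c,\kappa$ denote positive constants that may change from line to line. They may depend on $r$, $\beta$, the degree sequences and the counts under study. They do not depend on time, on the initial state, or on $n$ when $n$ is large.

## 3. Beginning of the epidemic

### 3.1. The Malthusian parameter

Let $(\eta_t)$ be the epidemic on a $\mathrm{GW}(q)$ tree started from its root, and let $b(t)$ be the mean number of vertices that it infects by time $t$. Let $a_0(t)=\mathbb E|\Gamma_v(0,t)|$. Let $a(t)$ be the mean size of the frontier of $\Gamma_v(0,t)$, the frontier of the empty set being $\{v\}$. By (2.2), $a=1+(\nu-1)a_0$.

The next proof adapts multiplicativity arguments used on regular trees in [14, 17, 18].

**Proposition 3.1.** *The limit $\alpha=\lim_{t\to\infty}t^{-1}\log a(t)$ exists. The analogous limits $\alpha_n$ for $q^{(n)}$ converge to $\alpha$. If $\alpha>0$, then*
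$$a(t)\le Ce^{\alpha t},\qquad \mathbb E|\eta_t|\ge ce^{\alpha t},\qquad \mathbb E|\Gamma_v(0,t)|^{1+\delta}\le Ce^{(1+\delta)\alpha t},\tag{3.1}$$
*and the same bounds hold for $(q^{(n)},\alpha_n)$.*

*Proof.* Without recoveries, the number $S\geq1$ of infected or frontier vertices jumps by a variable $X$ of law $q$, at rate at most $rS$. Since
$$S\big((S+X)^{1+\delta}-S^{1+\delta}\big)\le CS^{1+\delta}(1+X)^{1+\delta},$$
Gronwall's lemma bounds its moment of order $1+\delta$ at time $t$ by $e^{Ct}$.

We have
$$|\Gamma_v(0,u+t)|\le|\Gamma_v(0,u)|+\sum_{w\in\partial\Gamma_v(0,u)}|\Gamma_w(u,u+t)|.\tag{3.2}$$
Thus $a_0(u+t)\le a_0(u)+a(u)a_0(t)$, that is, $a(u+t)\le a(u)a(t)$. So $\alpha$ exists, $0\le\alpha\le C$, and $a(t)\ge e^{\alpha t}$. Considering the first arrow into $v$, and then all of them, gives
$$(1-e^{-r})\,b(t)\le a_0(t+1),\qquad a_0(t)\le r\int_0^tb(s)\,ds.\tag{3.3}$$

Let $f(t)$ be the mean number of frontier vertices of $\eta$ with an infectious parent at time $t$, so that $b(t)=1+r\int_0^tf$. Each such vertex is infected before $t+1$ with probability at least $c_0=e^{-\beta}(1-e^{-r})$. It then starts a copy of $\eta$ in its own subtree. Hence $b(t+1+s)\ge c_0f(t)b(s)$, and $b(k(t+1))\ge(c_0f(t))^k$ for all $k$. By (3.3), this forces
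$$c_0f(t)\le e^{\alpha(t+1)}.\tag{3.4}$$

Integrating twice, we get $e^{\alpha t}\le a(t)\le C(1+t)^2e^{\alpha t}$, and likewise for $q^{(n)}$. For fixed $t$, the value of $a(t)$ for $q^{(n)}$ converges to its value for $q$. Indeed, only finitely many degrees are involved, and the first paragraph gives uniform integrability. Therefore $\alpha_n\to\alpha$.

Suppose $\alpha>0$. Then (3.3) and (3.4) give $a(t)+b(t)\le Ce^{\alpha t}$. Since $b$ increases, for $t\geq u$,
$$e^{\alpha t}\le a(t)\le1+Ce^{\alpha(t-u)}+Cu\,b(t).$$
A large fixed $u$ yields $b(t)\ge ce^{\alpha t}$. Next, $\mathbb E|\eta_{t+u}|\ge e^{-\beta u}(b(t+u)-b(t))$, and a large fixed $u$ yields the second bound in (3.1).

For the last bound we use the inequality of von Bahr and Esseen [22]: independent centered variables satisfy $\mathbb E|\sum Z_i|^{1+\delta}\le2\sum\mathbb E|Z_i|^{1+\delta}$. Let $\ell(t)$ be the $L^{1+\delta}$ norm of $|\Gamma_v(0,t)|$. Centering the terms of the sum in (3.2), we obtain
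$$\ell(u+t)\le Ce^{Cu}e^{\alpha t}+4a(u)^{1/(1+\delta)}\ell(t).$$
Choose $u$ such that $4a(u)^{1/(1+\delta)}\le e^{\alpha u}/2$, and iterate. ∎

When $\alpha>0$, two consequences will be used repeatedly. First,
$$\mathbb E_x|\bar H_t|\le C\|F\|e^{\alpha t},\tag{3.5}$$
even if all the vertices of $F$ are kept infectious. Second, by Hölder's inequality, *any* random subset $B$ of $\partial H_s$ satisfies
$$\mathbb E\sum_{v\in B}|\Gamma_v(s,t)|\le Ce^{\alpha(t-s)}\,(\mathbb E|B|)^{\frac\delta{1+\delta}}\,(\mathbb E|\partial H_s|)^{\frac1{1+\delta}}.\tag{3.6}$$

Versions of the next statement for ordinary Galton–Watson trees appear in [9, 20]. We need it for $T$, with leaves allowed and for all values of the rates.

**Proposition 3.2.** *If $\theta>0$, then $\alpha>0$.*

*Proof.* Let $n_k$ be the mean number of vertices of generation $k$ ever infected by $\eta$. It suffices to find $k$ with $n_k>1$. Indeed, for some $u$, the mean number $m$ of those infected before time $u$ then exceeds $1$. Each starts a copy of $\eta$ in its subtree, so $b(t+u)\ge mb(t)$, and $\alpha>0$.

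*Case 1: $\eta$ survives with probability $\theta'>0$.* Run the epidemic on the generations $0,\dots,k$ only. Let $\tau_v$ be the total time during which a vertex $v$ of generation $k$ is infectious, and set $S_k=\sum_v\tau_v$. Condition on this finite tree and all its marks. By Jensen's inequality, with probability at least $e^{-r\nu S_k}$ no infection reaches generation $k+1$, and then $\eta$ dies out. By Lévy's zero–one law, $S_k\to\infty$ a.s. on survival.

Fix $j$ and a descendant $w$ of $v$, lying $j$ generations below it. Suppose $v$ is infectious for a duration $\tau$ within $[i,i+1)$. Then, with probability at least $2c_j\tau$, where $c_j>0$, the marks below $v$ during $[i,i+2)$ carry the infection to $w$. These attempts are independent for indices $i$ of the same parity. So $w$ is infected with conditional probability at least $1-e^{-c_j\tau_v}$. Summing over $v$ and $w$,
$$n_{k+j}\ge\nu^j\,\mathbb E(1-e^{-c_jS_k}).$$
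Thus $\liminf_kn_k\ge\nu^j\theta'$, which exceeds $1$ for large $j$.

*Case 2: $\eta$ dies out a.s.* Then survival on $T$ requires the root to be infectious at arbitrarily large times.

Let $\hat X_i$, $i\in\mathbb Z$, be i.i.d. with law $(kq_k/\nu)$. Build a tree $\hat T$ from a line $(w_i)_{i\in\mathbb Z}$ by attaching $\hat X_i-1$ independent $\mathrm{GW}(q)$ trees to $w_i$. Size-biasing increases a law stochastically, so $T$ can be realized as a subtree of $\hat T$ rooted at $w_0$.

Let $\sigma$ be the probability, given $\hat T$, that the epidemic from $w_0$ infects $w_0$ at arbitrarily large times. When this happens, the same is a.s. true of every vertex. The event $\{\sigma>0\}$ has positive probability and is shift invariant, so $\sigma>0$ a.s.

For $K\ge j$, let $\pi_{j,K}$ be the probability, given $\hat T$, that the epidemic from $w_0$ reaches $w_j$ using only $w_{-K},\dots,w_K$ and their attached trees. With $c_1=r/(r+\beta)$, we have $\pi_{j,K}\ge c_1^j$ and $\lim_K\pi_{j,K}\ge\sigma$. By dominated convergence, $j^{-1}\mathbb E\log\max(\sigma,c_1^j)\to0$. We can therefore fix $j$ and $K$ such that $\mathbb E\log\pi_{j,K}>-j\log\nu$.

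By the many-to-one formula [16], $n_k$ equals $\nu^k$ times the probability that the epidemic from $w_0$ reaches $w_k$ using $w_0,\dots,w_{k-1}$ and their attached trees. Take $k=2K+ij$, and restart the epidemic successively at $w_K,w_{K+j},\dots,w_{K+ij}$. The strong Markov property given $\hat T$, followed by Jensen's inequality, gives
$$n_k\ge\nu^kc_1^{2K}\exp(i\,\mathbb E\log\pi_{j,K}).$$
This tends to infinity with $i$. ∎

### 3.2. Convergence of the normalized process

For a count $N$, let $Y^N_t$ be $e^{-\alpha t}$ times the value of $N$ on the completion, with infectious set $\xi_t$.

**Theorem 1.** *Suppose $\alpha>0$. The following hold under $\mathbb P_x$, for every state $x$, and under $\mathbb P$.*

1. *The process $e^{-\alpha t}|\xi_t|$ converges in $L^1$ to a variable $W$, which is a.s. positive on survival. The function $w(x)=\mathbb E_xW$ satisfies $w(x)\le C\|x\|$, and $e^{-\alpha s}w(x_s)\to W$ in $L^1$. Moreover $\mathbb EW>0$, so $\theta>0$.*
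2. *For each connected admissible state $y$, $Y_t^{N_y}\to\gamma_y\,w(y)\,W/\mathbb EW$ in $L^1$.*
3. *For $(q^{(n)},\alpha_n)$ and every count $N$, $\mathbb E|Y^N_t-Y^N_{t'}|\to0$ as $t,t'\to\infty$, uniformly in large $n$. Consequently, if $t_n\to\infty$, the variables $Y^N_{t_n}$ computed with $(q^{(n)},\alpha_n)$ converge jointly in law to the limits above.*

*Proof.* A *pointed state* is a pair $\zeta=(x,v)$, where $v$ is a frontier vertex of $x$. Let $\sigma_v$ be the first infection time of $v$, and set
$$g_t(\zeta)=e^{-\alpha t}\,\mathbb E_xN(T_v,\xi_t\cap T_v),\qquad\varphi(\zeta)=\mathbb E_xe^{-\alpha\sigma_v},$$
$$Q_sf(\zeta)=e^{-\alpha s}\,\mathbb E_x\sum_{v'\in\partial H_s\cap T_v}f(x_s,v').$$

*Step 1. An eigenfunction.* The operators $Q_s$ form a positive semigroup, and $Q_s1\le e^{-\alpha s}a(s)\le C$. Opening the edges between $H_s$ and $\partial H_s$ shows that
$$\|g_{s+t}-Q_sg_t\|_\infty\le Ce^{-\alpha t}\qquad(s,t\ge0).\tag{3.7}$$
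Restarting at $\sigma_v$ and using (3.1), we get $0\le g_t\le C\varphi$. For the count $|\xi|$ we also get $g_t(\zeta)\ge c\,\mathbb E_x[e^{-\alpha\sigma_v};\sigma_v\le t]$.

For this last count, let $h$ be a pointwise limit of $u^{-1}\int_0^ug_t\,dt$ along a sequence $u\to\infty$. By (3.7) and dominated convergence,
$$Q_sh=h,\qquad c\varphi\le h\le C\varphi.\tag{3.8}$$
In particular, $g_t\le Ch$ for every count.

*Step 2. Convergence of the means.* Fix $k\ge1$ with $q_k>0$. Let $\mathcal U_R$ be the set of pointed states whose shape contains a path $v_0,\dots,v_R$ such that:

- $v_1,\dots,v_R$ have degree $k+1$ and no other neighbor in the shape;
- $v_R$ is the only infectious vertex among $v_1,\dots,v_R$;
- $v$ is a child of $v_R$.

We have $h\ge c$ on $\mathcal U_R$.

Couple two elements of $\mathcal U_R$ by using the same tree and marks beyond the edge $v_0v_1$. Let $L_R$ be as in Lemma A.1; it is proportional to $R$. The two epidemics send the same infections to $v$ before time $L_R$, unless arrows cross the path $v_1,\dots,v_R,v$ in order before that time. This has probability at most $(rL_R)^R/R!\le e^{-R}$.

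Outside this event, the epidemics differ in $T_v$ only on $\Gamma_v(L_R,t)$. In any case they differ in $T_v$ only on $\Gamma_v(0,t)$. By (3.1) and Hölder's inequality, the oscillations of $g_t$ and of $h$ on $\mathcal U_R$ are at most $Ce^{-\kappa R}$. Hence
$$\operatorname{osc}_{\,\mathcal U_R}(g_t/h)\le Ce^{-\kappa R}\qquad(t\ge0).\tag{3.9}$$

Fix $\varepsilon>0$, and $u\geq1$ with $e^{-\alpha(u-1)}\le\varepsilon$. Then $\varphi\le\varepsilon+\mathbb P_x(\sigma_v\le u-1)$. On $\{\sigma_v\le u-1\}$, the following event has conditional probability bounded below in terms of $R$ and $u$. There is a descending path $v=v_0,\dots,v_R$ of vertices with $k$ children each. Within one time unit the infection runs down this path, and $v_1,\dots,v_{R-1}$ recover. Until time $u$, no other mark occurs at $v_1,\dots,v_R$ or from $v_0$ to $v_1$. It follows that, for some $K=K(\varepsilon,R)$,
$$h\le C\varepsilon+K\,Q_u(h\mathbf 1_{\mathcal U_R}).\tag{3.10}$$

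We claim that $\mu(g_t)-\mu'(g_t)\to0$, uniformly over pairs of positive measures with masses at most a given $C_0$ and with $\mu(h)=\mu'(h)$.

The measures $\mu Q_s$ and $\mu'Q_s$ have bounded mass. By (3.10), there is $C_1$ such that any measure $\omega$ dominated by one of them, with $\omega(h)>C_1\varepsilon$, satisfies $\omega Q_u(h\mathbf 1_{\mathcal U_R})\ge\varepsilon/K$. Start from $\mu_0=\mu$ and $\mu_0'=\mu'$. As long as $\mu_j(h)=\mu_j'(h)>C_1\varepsilon$, we can thus write
$$\mu_jQ_u=\mu_{j+1}+\lambda_{j+1},\qquad\mu'_jQ_u=\mu'_{j+1}+\lambda'_{j+1},$$
where all measures are positive, $\lambda_{j+1}$ and $\lambda'_{j+1}$ are carried by $\mathcal U_R$, and $\lambda_{j+1}(h)=\lambda'_{j+1}(h)=\varepsilon/K$.

Each step lowers $\mu_j(h)$ by $\varepsilon/K$, so the procedure stops after $J\le CK/\varepsilon$ steps. By (3.7),
$$\mu(g_t)=\sum_{j=1}^J\lambda_j(g_{t-ju})+\mu_J(g_{t-Ju})+O(Je^{-\alpha(t-Ju)}),$$
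and similarly for $\mu'$. Using (3.9) and $g_t\le Ch$, we obtain
$$|\mu(g_t)-\mu'(g_t)|\le C\big(e^{-\kappa R}+\varepsilon+Je^{-\alpha(t-Ju)}\big).$$
This proves the claim.

Apply the claim to $\delta_\zeta$ and $\delta_\zeta Q_s$. Together with (3.7), it shows that $(g_t)$ is Cauchy for the uniform norm. Apply it next to $h(\zeta')\delta_\zeta$ and $h(\zeta)\delta_{\zeta'}$. This shows that the limit is $c_Nh$ for a constant $c_N$, which equals $1$ for the count $|\xi|$.

*Step 3. Concentration.* Let $t\ge s\ge1$. For $v\in\partial H_s$, set $Z_v=e^{-\alpha(t-s)}N(T_v,\xi_t\cap T_v)$. Then
$$Y^N_t=e^{-\alpha s}\sum_vZ_v+O(e^{-\alpha t}|\bar H_s|),\qquad\mathbb E[Z_v\mid\mathcal F_s]=g_{t-s}(x_s,v).$$

Define crowded and bad vertices as in Lemma A.1, for $H_s$ and the interval $[s,s+L_R]$. If $v$ is crowded, set $Z'_v=0$. Otherwise define $Z'_v$ like $Z_v$, but run the epidemic after time $s$ only on the ball of radius $R$ around $v$ in $\bar H_s$, together with the subtrees of the frontier vertices in this ball. If $v$ is not bad, both epidemics send the same infections to $v$ until time $s+L_R$. So
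$$|Z_v-Z_v'|\le Ce^{-\alpha(t-s)}\big(|\Gamma_v(s+L_R,t)|+\mathbf 1_{\{v\text{ bad}\}}|\Gamma_v(s,t)|\big).$$
By (3.5), (3.6) and Lemma A.1,
$$e^{-\alpha s}\,\mathbb E\sum_v|Z_v-Z'_v|\le C\|F\|\Big(e^{-\alpha L_R}+(e^{-R}+\Lambda^Re^{-\alpha s})^{\delta/(1+\delta)}\Big).$$

Given $\mathcal F_s$, split the frontier vertices that are not crowded into at most $\Lambda^R$ classes, with mutual distances larger than $2R$ in each class. Within a class the $Z_v'$ are conditionally independent. The von Bahr–Esseen inequality and (3.1) give
$$e^{-\alpha s}\,\mathbb E\Big|\sum_v\big(Z_v'-\mathbb E[Z_v'\mid\mathcal F_s]\big)\Big|\le C\|F\|\Lambda^Re^{-\alpha s\delta/(1+\delta)}.$$
Taking $R=\lceil cs\rceil$ with $c$ small, we conclude that
$$\mathbb E_x\Big|Y^N_t-e^{-\alpha s}\sum_{v\in\partial H_s}g_{t-s}(x_s,v)\Big|\le C\|F\|\big(e^{-\kappa s}+e^{-\alpha(t-s)}\big).\tag{3.11}$$

*Step 4. The limit.* Put $M_s=e^{-\alpha s}\sum_{v\in\partial H_s}h(x_s,v)$. By Step 2 and (3.11),
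$$\limsup_{t\to\infty}\mathbb E_x|Y^N_t-c_NM_s|\le C\|F\|e^{-\kappa s}.$$
Hence $Y_t^N$ is Cauchy in $L^1$. Calling $W$ the limit for the count $|\xi|$, we get $M_s\to W$ and $Y^N_t\to c_NW$. Also $w(x)=\sum_vh(x,v)\le C\|x\|$, so $M_s=e^{-\alpha s}w(x_s)$. The bounds are linear in $\|F\|$, so they can be averaged over the degree of the root of $T$. The lower bound in (3.8) gives $\mathbb EW>0$.

The estimates of Steps 2 and 3 involve the offspring law only through its moment of order $1+\delta$, the constants in (3.1), and lower bounds on $\alpha$, $\nu-1$ and $q_k$. They are therefore uniform for $q^{(n)}$. Together with convergence in law at each fixed time, this proves (3).

On survival, infinitely many distinct vertices are infected. Each starts, at its first infection, a copy of $\eta$ in its subtree, independent of the past. By (3.1), this copy has a positive normalized limit with a fixed positive probability, and then $W>0$. Lévy's zero–one law, applied at the successive first infections, completes the proof of (1).

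Finally, $T$ satisfies the mass transport principle [1]: under any isomorphism invariant rule, the root sends and receives the same mean mass. Let $y=(F',A')$, and choose a vertex $o'$ of $F'$. For each copy $\iota$, let each vertex $v$ send to $\iota(o')$ the probability, given $T$, that the epidemic from $v$ meets $\iota(A')$ at time $t$. By duality, the principle reads
$$\mathbb EN_y(T,\xi_t)=\gamma_y\,\mathbb E_y|\xi_t|.$$
Thus $c_{N_y}\mathbb EW=\gamma_yw(y)$, which proves (2). ∎

## 4. Large graph limit

### 4.1. The phase of exponential growth

The epidemic meets cycles once it has reached about $\sqrt n$ vertices. We show that the tree approximation nevertheless lasts until a small positive fraction of the population is infected.

**Proposition 4.1.** *Suppose $\alpha>0$. Let $x=(F,A)$ be admissible, and plant $F$ in $G_n$. Let $t_n\ge0$ and $\rho_n=\|F\|e^{\alpha_nt_n}/n$.*

(a) *The mean fraction of vertices reached by time $t_n$ by paths from $F\times[0,t_n]$ is at most $C\rho_n^{1/2}+o(1)$.*

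(b) *Fix finitely many counts, and suppose that $\rho_n$ is below a small constant depending on them. The epidemics from $A$ on $G_n$ and on the $q^{(n)}$-completion of $F$ can be coupled with the following property. Outside an event of probability $C\rho_n^{1/2}+o(1)$, their counts at time $t_n$ differ by at most a random variable of mean $Cn\rho_n^{1+\kappa}$.*

*Only the terms $o(1)$ depend on $F$.*

*Proof.* We may assume that $\rho_n$ is small. In this proof $\alpha$ stands for $\alpha_n$, and $\rho(t)=\|F\|e^{\alpha t}/n$.

*Step 1. The coupling.* We use a labeled tree, as in [14]. Consider the forest made of the completion of $F$ and of a sequence of independent *reserve* trees. Each vertex outside $F$ receives an independent uniform half-edge of $G_n$ as its label. Its children correspond to the other half-edges of the vertex that carries the label. The offspring law is thus $q^{(n)}$. Put marks on this forest.

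We explore $G_n$ along the paths from $F\times[0,\infty)$. Each discovered vertex has a *representative* in the forest, whose marks it uses from then on. The planted vertices are represented by $F$.

Suppose a path meets an arrow on an unpaired half-edge $e$, at a vertex represented by $u$. We read the label of the corresponding child $v$ of $u$. A label is *faulty* if it belongs to a vertex already discovered.

- If the label is not faulty, pair it with $e$, and represent the new vertex by $v$.
- Otherwise there is a *collision*. Go through the label of $v$ and then the labels of the unused reserve roots, until an unpaired half-edge other than $e$ appears. Pair it with $e$. If it belongs to a new vertex, represent that vertex by the reserve root.

At a collision, we declare *defective* the vertices $u$ and $v$, the reserve roots just read, and the representative of the other end of the new edge.

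This is rejection sampling, so the graph and the epidemic have the right law. Let $\Delta_t$ be the set reached by time $t$ by the forest paths that start at a defective vertex, at or after its declaration. Let $H_t$ now denote the union of $\Delta_t$ and of the set reached in the forest by time $t$ from $F\times[0,t]$.

After its last jump along an edge created by a collision, a graph path is a forest path issued from a defect. If it has no such jump, it is a forest path. Conversely, a forest path from $F$ that never sits at a declared defect is a graph path, by induction on its jumps. Identifying vertices with their representatives, we get
$$\{\text{vertices discovered by time }t\}\subset H_t,\qquad\xi^n_t\,\triangle\,\xi_t\subset\Delta_t.\tag{4.1}$$

*Step 2. The number of defects.* Let $u_0=(4\alpha)^{-1}\log n$. By (3.5), with probability $1-o(1)$, fewer than $n^{1/3}$ half-edges are discovered before both $u_0$ and the first collision. While this bound holds, at most $n^{1/3}$ labels are read, each faulty with probability $O(n^{-2/3})$. So a collision by time $u_0$ has probability $o(1)$.

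Let $\tau$ be the first time $t$ at which such an early collision occurs, or at which more than $n\rho(\lceil t\rceil)^{1/2}$ vertices have been discovered. From now on we declare defects only at the collisions in $(u_0,\tau]$. Then (4.1) holds before $\tau$. Its first inclusion also holds at $\tau$, in the absence of an early collision.

The construction of $H_t$ never looks into a subtree before adding its root to $H_t$. Therefore (2.2), (3.6) and Lemma A.1 apply to $H_t$. For integers $j\le\lceil t_n\rceil$, set
$$m_j=\max(\mathbb E|\bar H_j|,\,n\rho(j)).$$

By the Cauchy–Schwarz inequality, $\varepsilon n$ vertices carry at most a fraction $C\varepsilon^{1/2}$ of the half-edges. A label read by time $j\wedge\tau$ is thus faulty with conditional probability at most $C\rho(j)^{1/4}\le1/2$. In particular, the number of reserve trees used has finite mean, and $m_j<\infty$ by comparison with the epidemic without recoveries.

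Each label that is not faulty discovers a vertex, and there are at most three defects per faulty label. So the set $D_j$ of defects declared in $(j-1,j]$ satisfies
$$\mathbb E|D_j|\le C\rho(j)^{1/4}m_j.\tag{4.2}$$

*Step 3. The effect of the defects.* Let $j>u_0$, so that $\|F\|\le\rho(j)^{1/4}\,n\rho(j)$. Take
$$R=\Big\lfloor\frac{\log(1/\rho(j))}{8\log\Lambda}\Big\rfloor,\qquad I=[j-1,\,j-1+L_R].$$
Let $B_j$ be the set of vertices of $\bar H_j$ that are bad for $I$, or within distance $R$ of $D_j$. At most $\Lambda^R$ vertices that are not crowded lie within distance $R$ of a given defect. By Lemma A.1 and (4.2),
$$\mathbb E|B_j|\le2e^{-R}m_j+\Lambda^R(\|F\|+\mathbb E|D_j|)\le C\rho(j)^\kappa m_j.$$

The paths from $D_j$ cannot reach $\bar H_j\setminus B_j$ during $I$. Hence, by time $i\ge j$, they reach only:

- vertices of $B_j$;
- other vertices of $H_j$, and this only if $i>j-1+L_R$;
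- the sets $\Gamma_v(j,i)$, for $v\in\partial H_j\cap B_j$;
- the sets $\Gamma_v(j\vee(j-1+L_R),i)$, for $v\in\partial H_j$.

The second and fourth contributions have mean at most $Ce^{\alpha(i-j-L_R)}m_j$. The third is bounded by (3.6). Summing over $j$,
$$\mathbb E|\Delta_i|\le C\sum_{j\le i}e^{\alpha(i-j)}\rho(j)^\kappa m_j\le Cn\rho(i)^{1+\kappa}\max_{j\le i}\frac{m_j}{n\rho(j)}.$$
On the other hand, (2.2) and (3.5) give $m_i\le Cn\rho(i)+C\,\mathbb E|\Delta_i|$. Since $\rho(i)$ is small, the maximum above is bounded. Thus
$$m_i\le Cn\rho(i),\qquad\mathbb E|\Delta_i|\le Cn\rho(i)^{1+\kappa}.\tag{4.3}$$

By Markov's inequality,
$$\mathbb P(\tau\le t_n)\le o(1)+C\sum_{j\le\lceil t_n\rceil}\rho(j)^{1/2}\le C\rho_n^{1/2}+o(1).$$
On $\{\tau>t_n\}$, at most $Cn\rho_n^{1/2}$ vertices are discovered by time $t_n$. This proves (a).

*Step 4. The counts.* For the count $|\xi|$, (b) follows from (4.1) and (4.3). Let $J$ bound $\|y\|$ for the other counts $N_y$. On $\{\tau>t_n\}$, continue the exploration for $J$ rounds. In each round, pair by the same rule all the remaining half-edges of the discovered vertices of degree at most $J$.

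This multiplies the number of discovered vertices by at most $(1+J)^J$. As in (4.2), the set $D'$ of additional defects has mean size at most $Cn\rho_n^{5/4}$.

Every vertex of a copy counted in $G_n$ now has all its half-edges paired. At a representative that is not defective, all pairings agree with the forest. By (4.1), the counted copies that avoid $\Delta_{t_n}\cup D'$ are therefore the same in the graph and in the forest. The other copies number at most $C(|\Delta_{t_n}|+|D'|)$. This proves (b). ∎

### 4.2. Convergence of the epidemic curve

We can now prove the main result.

**Theorem 2.** *Suppose that Assumption 2.1 holds, and start the epidemic on $G_n$ from one uniformly chosen vertex.*

1. *If $\theta=0$, the number of vertices ever infected is tight.*
2. *If $\theta>0$, then $\alpha_n\to\alpha>0$. With $s_n=\log\log n$, the variable $W_n=e^{-\alpha_ns_n}I^n_{s_n}$ converges in law to $W$. For every $t_*>0$, (1.3) holds. Moreover, for every connected admissible state $x$,*
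$$\sup_{0\le t\le\alpha_n^{-1}\log n+t_*}\Big|U^n_x(t)-\psi_x\Big(\frac{W_ne^{\alpha_nt}}n\Big)\Big|\longrightarrow0\quad\text{in probability}.\tag{4.4}$$
3. *Both statements remain true for the uniform simple graph with the given degrees.*

*Proof.* *Step 1. The early epidemic.* Pair each half-edge when the epidemic first uses it. For fixed $s$, the history of the explored state $(x^n_u)_{u\le s}$ converges in total variation to that of $(x_u)_{u\le s}$ under $\mathbb P$. This proves (1).

Suppose now $\theta>0$, so that $\alpha_n\to\alpha>0$ by Propositions 3.1 and 3.2. By Step 2 of the previous proof, the epidemic agrees with that on the $q^{(n)}$-tree until time $s_n$, with probability tending to one. By Theorem 1, as $n\to\infty$ and then $s\to\infty$,
$$W_n-e^{-\alpha s}I^n_s\to0,\qquad W_n-e^{-\alpha s}w(x^n_s)\to0\qquad\text{in probability}.\tag{4.5}$$
In particular, $W_n$ converges in law to $W$.

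In Steps 2–4 we fix $x=(F,A)$ and $z>0$, and we define $t_n$ by $e^{\alpha_nt_n}=zn$. Constants may depend on $z$. We prove that
$$U^n_x(t_n)-\psi_x(zW_n)\longrightarrow0\quad\text{in probability}.\tag{4.6}$$
Take integers $K$ and $L$, and set $s=K+L$. A random variable $Z$ is called *negligible* if
$$\lim_{L\to\infty}\limsup_{K\to\infty}\limsup_{n\to\infty}\mathbb E(|Z|\wedge1)=0.$$

*Step 2. Splitting the early epidemic.* By Step 1, we may compute with the history up to time $s$ as if it took place on $T$. Call $H_K$ the *core*. For $v\in\partial H_K\cap H_s$, call the state $y_v=(H_s\cap T_v,\xi_s\cap T_v)$ a *piece*.

The size $\|y_v\|$ is at most $S_v=\sum_{u\in\Gamma_v(K,s)}(1+d_u)$. Given $\mathcal F_K$, this variable is integrable, with a law that depends only on $L$. Choose $J=J(L)$ such that $\mathbb E[S_v;S_v>J]\le1$. A piece is *small* if $\|y_v\|\le J$, and *large* otherwise. By (3.5),
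$$\mathbb E\sum_{v\text{ large}}\|y_v\|\le Ce^{\alpha K}.\tag{4.7}$$

Compare the epidemic after time $s$ with the one in which the edge above each piece is redirected to a new independent $\mathrm{GW}(q)$ tree, keeping its arrows, and the rest of $T$ is discarded. At time $s+t$, they differ only on the core, on the sets $\Gamma_v(s,s+t)$ for $v\in\partial H_K$, and on the analogous sets in the new trees. Given $\mathcal F_K$, each of these sets has mean size at most $a_0(t)$. Multiply by $e^{-\alpha t}$ and let $t\to\infty$. Fatou's lemma gives
$$\mathbb E\Big|w(x_s)-\sum_vw(y_v)\Big|\le Ce^{\alpha K}.$$
Set $V=e^{-\alpha s}\sum_{v\text{ small}}w(y_v)$. By (4.5), (4.7) and the bound $w(y)\le C\|y\|$,
$$W_n-V\ \text{ is negligible}.\tag{4.8}$$

*Step 3. Detaching the pieces.* Given the history up to time $s$, the graph $G_n$ is a CM with the shape of $x^n_s$ planted. For each free half-edge of the core, pick an independent uniform oriented edge of $G_n$. Use the edges picked to open, as in Lemma A.3, the edges that join the core to the pieces. Call $G'$ the new graph, and keep the same marks. By Lemmas A.2 and A.3, the following holds given the history, up to $o(1)$ in total variation:
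$$G'\text{ is an unconditioned CM, and the pieces are independent uniform copies in it.}\tag{4.9}$$

Let $\xi'$ be the set reached in $G'$ at time $t_n$ from the vertices of the small pieces that are infectious at time $s$. We show that $|\xi'\,\triangle\,\xi^n_{t_n}|/n$ is negligible.

Let $D$ consist of the core, its neighbors in $G_n$, and the endpoints of the edges picked. Every modified edge has both its endpoints in $D$. After its last visit to $D$, a path in either graph is therefore a path in both. So a vertex of $\xi'\,\triangle\,\xi^n_{t_n}$ is reached either in $G_n$ from $D\times[s,t_n]$, or in $G'$ from a large piece after time $s$.

For the first possibility, condition only on the history up to time $K$, and reveal the edges that define $D$. With probability $1-o(1)$ they form an admissible planted shape. Its size $\|D\|$ converges in law to a variable of mean at most $Ce^{\alpha K}$. The marks after time $s$ are independent of $(G_n,D)$. By Proposition 4.1(a) and Jensen's inequality, the mean fraction reached is asymptotically at most
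$$C(e^{\alpha K}e^{-\alpha s})^{1/2}=Ce^{-\alpha L/2}.$$

For the second possibility, (4.9) and Lemma A.2 allow us to regard $G'$ as a CM in which only the large pieces are planted. Proposition 4.1(a) and (4.7) give the same bound.

Let $U'$ be the proportion of copies $\iota$ of $F$ in $G'$ with $\iota(A)\cap\xi'=\emptyset$. The number of edges in which $G_n$ and $G'$ differ is tight in $n$. By (2.1), $U_x^n(t_n)-U'$ is therefore negligible.

*Step 4. The product formula.* Let $j\in\{1,2\}$. Pick $j$ independent uniform copies of $F$ in $G'$. Let $\hat\xi$ be the set of vertices at time $s$ from which a path leads to one of their sets $\iota(A)$ at time $t_n$. These sets all avoid $\xi'$ if and only if $\hat\xi$ avoids the infectious vertices of every small piece. By (4.9),
$$\mathbb E[(U')^j\mid x^n_s]=\hat{\mathbb E}\prod_{v\text{ small}}(1-\pi_{y_v})+o(1),\tag{4.10}$$
where $\pi_y$ is $N_y(G',\hat\xi)$ divided by the number of copies in $G'$ of the shape of $y$. The expectation $\hat{\mathbb E}$ is over $(G',\hat\xi)$, taken independent of the history.

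By duality and Lemma A.2, $\hat\xi$ is the epidemic at time $t_n-s$ started from $j$ disjoint planted copies of $x$, up to $o(1)$ in total variation. Proposition 4.1(b) applies with $\rho_n\to j\|F\|ze^{-\alpha s}$, which tends to $0$ as $K\to\infty$. The small pieces belong to a finite family of connected admissible states, which does not depend on $K$.

By Theorem 1 and (2.1), we obtain the following joint convergence in law over this family, as $n\to\infty$ and then $K\to\infty$:
$$e^{\alpha s}\pi_y\longrightarrow z\,w(y)\,\frac{\hat W}{\mathbb EW}.$$
Here $\hat W$ is a sum of $j$ independent variables, each with the law of $W$ under $\mathbb P_x$.

The number of pieces divided by $e^{\alpha s}$ is tight, and each $\pi_y$ tends to $0$. So the product in (4.10) may be replaced by $\exp(-zV\hat W/\mathbb EW)$. Thus
$$\mathbb E[(U')^j\mid x^n_s]-\psi_x(zV)^j\ \text{ is negligible for }j=1,2.$$
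Expanding the square, we see that $U'-\psi_x(zV)$ is negligible. Since $\psi_x$ is Lipschitz, (4.8) and Step 3 give (4.6).

*Step 5. Uniformity in time.* By Proposition 4.1(a), the mean fraction infected before time $\alpha_n^{-1}\log n-t'$ is at most $Ce^{-\alpha t'/2}+o(1)$. For large $t'$, both terms in (4.4) are thus close to $1$ on this initial interval.

The remaining interval has bounded length. During a time $\varepsilon$ there are at most $C\varepsilon n$ marks in the whole graph, with probability tending to one. Each changes $U^n_x$ by $O(1/n)$. Applying (4.6) on a grid of mesh $\varepsilon$, and letting $\varepsilon\to0$, we obtain (4.4).

Take for $x$ a single vertex of degree $k$, with $A=F$, and sum with the weights $p^{(n)}_k$. Since these laws converge to $p$, we obtain (1.3).

*Step 6. Simple graphs.* Because $\sum_id_i^2=O(n)$, the probability that $G_n$ is simple is bounded away from $0$ [11]. Given this event, $G_n$ is uniform. The convergences in probability (1.3), (2.1), (4.4) and (4.5) are preserved by the conditioning. By (2.1), the history up to a fixed time has the same limit law as before. This gives (1) and, with (4.5), the limit law of $W_n$. ∎

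### 4.3. Proof of the limiting equations

**Proposition 4.2.** *Suppose $\theta>0$. The functions $u_x(t)=\psi_x(e^{\alpha t})$ solve (1.4) on $\mathbb R$. If $u^\varepsilon$ is the unique bounded solution on $[0,\infty)$ with $u_x^\varepsilon(0)=(1-\varepsilon)^{|A|}$, then*
$$u_x(t)=\lim_{\varepsilon\to0}u_x^\varepsilon\big(t-\alpha^{-1}\log(\varepsilon\,\mathbb EW)\big).$$

*Proof.* The Markov property gives $u_x(t+s)=\mathbb E_xu_{x_s}(t)$, and (1.4) is the backward equation of the chain $(x_s)$. This chain does not explode, so bounded solutions of the initial value problem are unique, and $u^\varepsilon_x(t)=\mathbb E_x(1-\varepsilon)^{|\xi_t|}$. The limit follows from Theorem 1. ∎

**Corollary 4.3.** *Let $0<i<\theta$, and let $\tau^n_i$ be the first time at which $I^n_t\ge in$. Then*
$$\alpha_n\tau_i^n-\log n\longrightarrow\log\Phi^{-1}(i)-\log W\quad\text{in law on }(-\infty,+\infty].$$
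*The convergence is joint over finitely many levels $i$, and the limit is finite with probability $\theta$.*

*Proof.* The function $\Phi$ is continuous and strictly increasing, from $0$ to $\mathbb P(W>0)=\theta$. By (1.3), for every $y\in\mathbb R$, the maximum of $I^n_t/n$ up to time $\alpha_n^{-1}(\log n+y)$ differs from $\Phi(W_ne^y)$ by a term tending to $0$ in probability. The result follows from the convergence in law of $W_n$. ∎

In a major outbreak, the passage from prevalence $i$ to prevalence $i'\in(i,\theta)$ thus takes the asymptotically deterministic time $\alpha^{-1}\log(\Phi^{-1}(i')/\Phi^{-1}(i))$. The cutoff found in [14] therefore has a window of order one.

**Remark 1.** One may replace $\alpha_n$ by $\alpha$ if $\sum_k|q^{(n)}_k-q_k|=O(n^{-c})$ for some $c>0$. Indeed, the epidemics on the two trees can then be coupled until time $t_n=c'\log n$, for $c'$ small. By Theorem 1, both $e^{-\alpha_nt_n}|\xi_{t_n}|$ and $e^{-\alpha t_n}|\xi_{t_n}|$ converge in law to $W$. This forces $(\alpha_n-\alpha)\log n\to0$.

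**Remark 2.** With many initial cases the curve is the same, and the delay is no longer random. Infect $k_n$ independent uniform vertices, where $k_n\to\infty$ and $k_n=o(n)$, and let $k_ne^{\alpha_nt_n}/n\to z>0$. In the notation of Step 4, with $s=0$, the $j$th moment of $U^n_x(t_n)$ is $\mathbb E(1-|\hat\xi|/n)^{k_n}$. Proposition 4.1(b) and Theorem 1 then give $U^n_x(t_n)\to\psi_x(z\,\mathbb EW)$ in probability.

## Appendix: Explored trees and random matchings

Consider the completion of a shape $F$, possibly together with a sequence of independent reserve $\mathrm{GW}(q)$ trees. Let $H\supset F$ be a random finite set, closed under taking parents. Assume that for each $v\notin F$, the event $\{v\in H\}$ is independent of $T_v$ and of its marks.

**Lemma A.1.** *There is an integer $\Lambda\geq2$, depending only on $\delta$ and on a bound for $\sum_kk^{1+\delta}q_k$, with the following property. Let $R\ge1$, let $L_R=R/(e^2\Lambda^2r)$, and let $I$ be a deterministic interval of length $L_R$.*

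*Call $v\in\bar H$* crowded *if more than $\Lambda^R$ vertices of $\bar H$ lie within distance $2R$ of $v$. Call it* bad *if it is crowded, or if arrows cross in order, during $I$, some self-avoiding path of length $R$ ending at $v$. Then*
$$\mathbb E\,\#\{\text{bad vertices}\}\le2e^{-R}\,\mathbb E|H|+\Lambda^R\|F\|.$$
*If $v$ is not bad, no infection path goes during $I$ from a vertex at distance at least $R$ to $v$.*

*Proof.* The last assertion holds because a path in a tree must cross the edges of the geodesic in order.

The mean number of vertices within distance $2R$ of $F$ is at most $(1+\nu)^{2R}\|F\|$, which is at most $\Lambda^R\|F\|$ for large $\Lambda$. To any other $v\in\bar H$, assign its ancestor $u$ lying $2R$ generations above it. If there is none, assign the root $u$ of its reserve tree. Then $u\in H\setminus F$, and the ball of radius $2R$ around $v$ lies in the generations $0,\dots,4R$ of $T_u$.

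Let $Y_u$ be the total size of these generations. Minkowski's inequality, applied generation by generation, gives $\mathbb EY_u^{1+\delta}\le C^R$. For large $\Lambda$,
$$\mathbb E[Y_u;Y_u>\Lambda^R]\le C^R\Lambda^{-\delta R}\le e^{-R}.$$
If $Y_u\le\Lambda^R$, no vertex assigned to $u$ is crowded. Given the tree, the mean number of paths of length $R$ in these generations that are crossed during $I$ is then at most $\Lambda^{2R}(rL_R)^R/R!\le e^{-R}$. Summing over $u$ by Wald's identity concludes the proof. ∎

**Lemma A.2.** *Let $F_1,\dots,F_j$ be connected admissible shapes. The law of $G_n$ with independent uniform copies of these shapes is within $o(1)$, in total variation, of the law obtained by planting their disjoint union.*

*Proof.* The planted law is uniform over the pairs made of a matching and a tuple of disjoint copies. The other law gives such a pair a weight proportional to $\prod_i(\#\text{copies of }F_i/n)^{-1}$, and its copies are disjoint with probability $1-o(1)$. The ratios $\#\text{copies of }F_i/n$ are bounded, and they converge in probability to positive constants by (2.1). The result follows. ∎

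**Lemma A.3.** *Plant an admissible shape $F$, and let $F'$ be obtained by opening some of its edges. For each opened edge $\{e,f\}$, pick an independent uniform half-edge $e'$, with partner $f'$. Replace the pairs $\{e,f\},\{e',f'\}$ by $\{e,e'\},\{f,f'\}$. Do nothing unless the edges picked are distinct and avoid the vertices of $F$. The resulting law is within $o(1)$, in total variation, of the law obtained by planting $F'$.*

*Proof.* The edges picked are distinct and avoid $F$ with probability $1-o(1)$. On this event, the new matching determines the old matching and the half-edges picked. It is therefore uniform among the matchings that contain $F'$ and pair the opened half-edges outside $F$. These matchings have probability $1-o(1)$ when $F'$ is planted. ∎
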